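\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\lb}{\overline{\lambda}}
\newcommand{\PJ}{P_{\mathrm{JS}}}
\newcommand{\PZ}{P_{\mathrm{zz}}}
\newcommand{\PG}{P_{\mathrm{GD}}}
\newcommand{\Tmix}{T_{\mathrm{mix}}}
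\newcommand{\sd}{\mathbin{\triangle}}

\title{Optimal Mixing of the Jerrum-Sinclair Chain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every fixed edge weight $\lambda>0$, we prove that the Jerrum-Sinclair chain and the Glauber dynamics on matchings mix in $O(m\log n)$ steps on every simple graph with $n$ vertices and $m$ edges. This is optimal. It improves the $\widetilde O(\Delta^2m)$ bound of Chen, Feng, Ju, Miao, Yin and Zhang, where $\Delta$ is the maximum degree, and the recent $O(m\log^2n)$ bound of Miao and Yin. We also determine the worst-case modified log-Sobolev and log-Sobolev constants of both chains: they are $\Theta(1/m)$ and $\Theta(1/(m\log\Delta))$.

The main tool is an entropic independence inequality whose constant tends to $1$ polynomially as $\lambda\to0$, at the price of an error term that the Dirichlet form absorbs. We prove it by a maximum principle.
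\end{abstract}

\section{Introduction}\label{sec:intro}

A large combinatorial family is often sampled by running a Markov chain on it, and the cost of a sample is then governed by the chain's mixing time. Matchings are the example on which much of this theory was built. Jerrum and Sinclair~\cite{JS89} introduced canonical paths in order to sample them, and the right order of the mixing time of their chain has been unknown since.

Throughout, $G=(V,E)$ is a simple graph with $n$ vertices, $m\ge1$ edges and maximum degree~$\Delta$. The \emph{monomer-dimer distribution} with edge weight $\lambda>0$ gives a matching $M$ probability $\mu(M)\propto\lambda^{|M|}$. A vertex not covered by $M$ is \emph{free}. We write $\lb=\max\{1,\lambda\}$. From a matching $M$, the Jerrum-Sinclair chain $\PJ$ moves as follows.
\begin{enumerate}
\item Draw a uniformly random edge $e$.
\item Form a proposal $M'$. It is $M-e$ if $e\in M$ (a \emph{down} move), $M+e$ if both ends of $e$ are free (an \emph{up} move), and $M+e-e'$ if one end is free and the other is covered by $e'$ (an \emph{exchange}). In all other cases it is $M$.
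\item Move to $M'$ with probability $\min\{1,\mu(M')/\mu(M)\}$.
\end{enumerate}
Its lazy version is $\PZ=(\PJ+I)/2$. The Glauber dynamics $\PG$ draws a uniformly random edge and resamples it given all the others. For a chain $P$, let $\Tmix(P,\varepsilon)$ be the number of steps needed to come within total variation distance $\varepsilon$ of $\mu$ from the worst start, and let $\Tmix(P)=\Tmix(P,1/(2\ee))$.

Canonical paths give $\Tmix(\PZ)=O_\lambda(mn^2\log n)$~\cite{JS89,Sin92}. For bounded degree, Chen, Liu and Vigoda~\cite{CLV21} obtained $O_{\lambda,\Delta}(m\log n)$ for $\PG$. Chen, Feng, Ju, Miao, Yin and Zhang~\cite{CFJMYZ25} proved
\[
\Tmix(\PZ)=O_\lambda\bigl(\Delta m\cdot\min\{n,\Delta\log\Delta\cdot\log n\}\bigr)
\]
and asked for the sharp bound. Chen, Chen and Zhang~\cite{CCZ26} then showed that the relaxation time is $O_\lambda(m)$ for all degrees, which led to the best mixing bound known to us.

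\begin{theorem}[Miao and Yin~\cite{MY26}]
For $P\in\{\PZ,\PG\}$, one has $\Tmix(P)=O_\lambda(m\log^2n)$.
\end{theorem}

This is a factor $\log n$ above the coupon-collector lower bound. The proof goes through a log-Sobolev inequality with constant $\Omega_\lambda(1/(m\log n))$. On complete graphs that constant cannot be improved (Proposition~\ref{prop:lower}), so closing the gap needs another route. We close it.

\begin{theorem}\label{thm:simple}
For every $\lambda>0$, every simple graph $G$, every $0<\varepsilon\le1/2$ and $P\in\{\PZ,\PG\}$,
\[
\Tmix(P,\varepsilon)=O_\lambda\Bigl(m\log\frac n\varepsilon\Bigr).
\]
Conversely, $\Tmix(P)=\Omega_\lambda(m\log n)$ whenever $G$ has $\Omega(n)$ isolated edges, whatever the rest of $G$ is.
\end{theorem}

The upper bound comes from a modified log-Sobolev inequality with constant $\Omega_\lambda(1/m)$. The same argument gives the optimal log-Sobolev constant. Both are stated in Theorem~\ref{thm:main}. The hidden constants are exponential in $\lambda$ for large $\lambda$, and we have not been able to make them polynomial. For the Poincar\'e constant we can do so, losing one logarithm (Theorem~\ref{thm:poly}).

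Two ideas drive the proof.
\begin{itemize}
\item The field dynamics lowers the edge weight continuously from $\lambda$ to $0$. Entropic independence controls the entropy lost on the way, but for matchings the loss is not integrable near $0$. We allow an \emph{overflow} term, supported on edges with unusually large marginals, and show that its total over all weights is bounded by the Dirichlet form.
\item To prove entropic independence with overflow, we look at the external field for which the inequality is worst. If this field is bounded, a covariance estimate applies. If it is large on some edge, deleting the two ends of a suitable edge gives an even worse field, which is impossible.
\end{itemize}

\section{Technical Results and Proof Outline}\label{sec:outline}

For a chain $P$ reversible with respect to $\mu$, let $\cE_P(f,g)=\frac12\sum_{x,y}\mu(x)P(x,y)(f(x)-f(y))(g(x)-g(y))$. The Poincar\'e, log-Sobolev and modified log-Sobolev constants are the largest $\gamma(P)$, $\rho(P)$ and $\rho_0(P)$ such that, for all $f>0$,
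\[
\gamma\Var_\mu f\le\cE_P(f,f),\qquad
\rho\Ent_\mu f\le\cE_P(\sqrt f,\sqrt f),\qquad
\rho_0\Ent_\mu f\le\cE_P(f,\log f).
\]
Here $\Ent_\mu f=\E_\mu[f\log f]-\E_\mu f\log\E_\mu f$. It is standard that $\rho_0\le2\gamma$, and that $\ee^{t(P-I)}$ contracts relative entropy by a factor $\ee^{-\rho_0t}$~\cite{BT06}. We also use the variational inequality
\begin{equation}\label{eq:DV}
\KL(\nu\|\mu)\ge\E_\nu g-\log\E_\mu\ee^g,
\end{equation}
and we write $\psi(a,b)=a\log(a/b)-a+b\ge0$.

\subsection{Rapid mixing via entropic independence with overflow}

Let $\Omega\subseteq2^E$ be any downward-closed family. The \emph{weight-$s$ distribution} on $\Omega$ gives $M$ probability proportional to $s^{|M|}$. The \emph{link} of $S\in\Omega$ is $\Omega^S=\{N\subseteq E\setminus S:S\cup N\in\Omega\}$. For a distribution $\mu$ on sets, $\mu_e$ is the probability of containing $e$, and
\[
\cD_\mu(f,g)=\E_{M\sim\mu}\sum_{e\in M}\bigl(f(M)-f(M-e)\bigr)\bigl(g(M)-g(M-e)\bigr).
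\]

\begin{definition}[entropic independence with overflow]\label{def:EI}
The family $\Omega$ is \emph{$(\kappa,\beta)$-entropically independent at weight $s$} if, on every link, the weight-$s$ distribution $\mu$ and every fully supported distribution $\nu$ satisfy
\begin{equation}\label{eq:EI}
\sum_e\psi(\nu_e,\mu_e)\le\kappa\KL(\nu\|\mu)+\beta\sum_e(\nu_e-\sqrt s)_+ .
\end{equation}
The sums are over elements with $\mu_e>0$.
\end{definition}

With $\beta=0$ this is the entropic stability of~\cite{CE22}, a variant of entropic independence~\cite{AJKPV22}.

\begin{theorem}\label{thm:general}
Let $\mu$ be the weight-$\lambda$ distribution on $\Omega$ and let $\beta\ge0$. Suppose that $\Omega$ is $(\kappa(s),\beta\one[s\le1/4])$-entropically independent at every weight $s\le\lambda$, where $\kappa\ge1$ and
\[
J=\int_0^\lambda\frac{\kappa(s)-1}{s}\,ds<\infty.
\]
Then the following hold for all $f>0$.
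\begin{enumerate}
\item $\Ent_\mu f\le(1+4\beta)\,\ee^J\,\cD_\mu(f,\log f)$.
\item Suppose also that, for some $s_*\le\lambda$, the weight-$s_*$ distribution $\pi$ on every link satisfies $\Ent_\pi g\le A\,\cD_\pi(\sqrt g,\sqrt g)$ for all $g>0$. Then
$\Ent_\mu f\le\ee^J\bigl(A+12\beta\log(\lambda/s_*)\bigr)\cD_\mu(\sqrt f,\sqrt f)$.
\end{enumerate}
\end{theorem}

The chains we study run in discrete time. The next lemma handles the conversion.

\begin{lemma}\label{lem:mix}
If $P$ is reversible and positive semidefinite, and $\mu_{\min}=\min_x\mu(x)$, then for $\varepsilon\le1/2$,
\[
\Tmix(P,\varepsilon)=O\Bigl(\frac1{\rho_0(P)}\log\frac{2+\log(1/\mu_{\min})}{\rho_0(P)\,\varepsilon}\Bigr).
\]
\end{lemma}

Both statements are proved in Section~\ref{sec:general}.

\subsection{Entropic independence via a maximum principle}

When $\Omega$ is the family of matchings of $G$, each link is the family of matchings of an induced subgraph. Our main technical result verifies Definition~\ref{def:EI} in this case.

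\begin{theorem}\label{thm:EI}
The matchings of any simple graph are
\begin{enumerate}
\item $(102+100s,\,0)$-entropically independent at every weight $s>0$;
\item $(1+240s^{1/4},\,120)$-entropically independent at every weight $s\le240^{-4}$.
\end{enumerate}
\end{theorem}

\begin{remark}
The overflow term is needed. Take $K_{N,N}$ with $s=6/N$, and let $\nu$ approach the point mass on a perfect matching. By Stirling's formula, $\KL(\nu\|\mu)\sim N\log N$, and the left side of~\eqref{eq:EI} is larger by $(1/3+o(1))N$. So $\beta=0$ forces $\kappa(s)-1=\Omega(1/\log(1/s))$, and $J$ diverges.
\end{remark}

For the log-Sobolev constant we also need a base case.

\begin{lemma}\label{lem:base}
If $\lambda\le(10^4\Delta)^{-2}$, the monomer-dimer distribution satisfies $\Ent_\mu f\le5(1+\log\frac1\lambda)\,\cD_\mu(\sqrt f,\sqrt f)$ for all $f>0$.
\end{lemma}

\subsection{Application to the Jerrum-Sinclair chain}

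The following is the formal version of the upper bound in Theorem~\ref{thm:simple}.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that, for every simple graph, every $\lambda>0$ and $P\in\{\PZ,\PG\}$,
\[
\rho_0(P)\ge\frac{\ee^{-C\lb}}{m}\qquad\text{and}\qquad
\rho(P)\ge\frac{\ee^{-C\lb}}{m\log(2\Delta+1/\lambda)}.
\]
Consequently $\Tmix(P,\varepsilon)=O_\lambda(m\log(n/\varepsilon))$.
\end{theorem}

\begin{proof}
Use part 2 of Theorem~\ref{thm:EI} for $s\le240^{-4}$ and part 1 for larger $s$. Then Theorem~\ref{thm:general} applies with $\beta=120$ and $J=O(\lb)$. In its second part take $s_*=\min\{\lambda,(10^4\Delta)^{-2}\}$ and use Lemma~\ref{lem:base}.

Both chains make each down move with probability at least $1/(2\lb m)$. Hence $\cE_P\ge\cD_\mu/(2\lb m)$ on the pairs $(f,\log f)$ and $(\sqrt f,\sqrt f)$, which gives the two bounds. Both chains are positive semidefinite, and $\log(1/\mu_{\min})\le n\log n+n|\log\lambda|$. So Lemma~\ref{lem:mix} gives the mixing time.
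\end{proof}

For fixed $\lambda$, all three bounds are attained up to constants.

\begin{proposition}\label{prop:lower}
Let $P\in\{\PZ,\PG\}$. If $G$ has $r\ge1$ isolated edges, then $\rho_0(P)\le2/m$, and $\Tmix(P)=\Omega_\lambda(m\log r)$ as $r\to\infty$. If $G$ has a component $K_{2k}$ with $k\ge2$, then $\rho(P)=O(1/(m\log k))$.
\end{proposition}

Theorem~\ref{thm:EI}, Lemma~\ref{lem:base} and Proposition~\ref{prop:lower} are proved in Section~\ref{sec:app}.

\section{General Approach to Mixing Times}\label{sec:general}

\subsection{Rapid mixing via entropic independence with overflow}

We use the localization behind the field dynamics~\cite{CFYZ21,CE22}. Fix $f>0$ with $\E_\mu f=1$, let $\nu=f\mu$, and put $r_e(M)=f(M)/f(M-e)$ for $e\in M$. Then
\begin{equation}\label{eq:forms}
\cD_\mu(f,\log f)=\E_\nu\sum_{e\in M}(1-r_e^{-1})\log r_e,\qquad
\cD_\mu(\sqrt f,\sqrt f)=\E_\nu\sum_{e\in M}(1-r_e^{-1/2})^2.
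\end{equation}
Draw $M\sim\nu$, give its elements independent rate-one exponential clocks, and let $S_t$ be the set of those that have rung by time $t$. Let $s_t=\lambda\ee^{-t}$, let $\mu_t^S$ be the weight-$s_t$ distribution on $\Omega^S$, and let $F_t(S)=\E_{N\sim\mu_t^S}f(S\cup N)$. By Bayes' rule, given $S_t=S$ the remainder $M\setminus S$ has law $\nu_t^S=f_t^S\mu_t^S$, where $f_t^S(N)=f(S\cup N)/F_t(S)$. Define
\[
H(t)=\E\KL(\nu_t^{S_t}\|\mu_t^{S_t})=\Ent_\mu f-\E\log F_t(S_t).
\]
The next lemma collects standard identities; compare~\cite{CE22,CCCYZ25}.

\begin{lemma}\label{lem:local}
We have $H(0)=\Ent_\mu f$. With $S=S_t$ inside the expectations,
\begin{enumerate}
\item[(a)] $-H'(t)=\E\sum_e\psi\bigl((\nu_t^S)_e,(\mu_t^S)_e\bigr)$;
\item[(b)] $\E\,\cD_{\mu_t^S}\bigl(\sqrt{f_t^S},\sqrt{f_t^S}\bigr)=\ee^{-t}\,\cD_\mu(\sqrt f,\sqrt f)$;
\item[(c)] $\lim_{t\to\infty}\ee^tH(t)\le\cD_\mu(f,\log f)$.
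\end{enumerate}
\end{lemma}

\begin{proof}
The process $S_t$ jumps from $S$ to $S+e$ at rate $(\nu_t^S)_e$. Moreover
\[
\frac{F_t(S+e)}{F_t(S)}=\frac{(\nu_t^S)_e}{(\mu_t^S)_e},\qquad
\partial_t\log F_t(S)=\sum_e\bigl((\mu_t^S)_e-(\nu_t^S)_e\bigr).
\]
This gives (a). Part (b) follows from~\eqref{eq:forms}, because passing to $f_t^S$ does not change the ratios $r_e$, and each $e\in M$ lies outside $S_t$ with probability $\ee^{-t}$.

As $t\to\infty$, the law of $S_t$ tends to $\nu$, and $\KL(\nu_t^S\|\mu_t^S)=s_t\sum_{\{e\}\in\Omega^S}\psi(r_e(S+e),1)+O(s_t^2)$. So the limit in (c) equals $\E_\mu\sum_{e\in M}\psi(f(M),f(M-e))$. Now use $\psi(a,b)\le(a-b)\log(a/b)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
We first bound the overflow. If $e\in N$ and $r_e(S\cup N)\le s_t^{-1/2}$, then $\nu_t^S(N)\le\sqrt{s_t}\,\nu_t^S(N-e)$. Such sets $N$ therefore have total probability at most $\sqrt{s_t}$, and
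\[
\bigl((\nu_t^S)_e-\sqrt{s_t}\bigr)_+\le\nu_t^S\bigl\{N\ni e:\ r_e(S\cup N)>s_t^{-1/2}\bigr\}.
\]
Sum over $e$ and average over $S=S_t$. By~\eqref{eq:EI} and Lemma~\ref{lem:local}(a),
\[
-H'(t)\le\kappa(s_t)H(t)+\beta\ee^{-t}R(t),\qquad
R(t)=\E_\nu\sum_{e\in M}\one\bigl[r_e^{-2}<s_t\le1/4\bigr].
\]
Apply Gr\"onwall's inequality to $\ee^tH(t)$. For every $T\ge0$ we get
\begin{equation}\label{eq:gronwall}
H(0)\le\ee^J\Bigl(\ee^TH(T)+\beta\int_0^TR(t)\,dt\Bigr).
\end{equation}
A pair $(M,e)$ contributes to $R$ only if $r_e>2$, and then for a period of length at most $2\log r_e$. Hence~\eqref{eq:forms} gives
\[
\int_0^\infty R(t)\,dt\le4\,\cD_\mu(f,\log f),\qquad R(t)\le12\,\cD_\mu(\sqrt f,\sqrt f).
\]
For part 1, let $T\to\infty$ in~\eqref{eq:gronwall} and use Lemma~\ref{lem:local}(c). For part 2, take $T=\log(\lambda/s_*)$. The hypothesis and Lemma~\ref{lem:local}(b) give $\ee^TH(T)\le A\,\cD_\mu(\sqrt f,\sqrt f)$.
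\end{proof}

\subsection{From continuous to discrete time}

\begin{proof}[Proof of Lemma~\ref{lem:mix}]
Let $L=\log(1/\mu_{\min})$, and fix a state $x$ and an integer $k\ge1$. By Pinsker's inequality, $\ee^{k(P-I)}(x,\cdot)$ is within total variation distance $\sqrt L\,\ee^{-\rho_0k/2}$ of $\mu$. Since $\ee^{-k}k^k/k!\ge1/(\ee\sqrt k)$, we have $P^k\le\ee\sqrt k\,\ee^{k(P-I)}$ entrywise.

It follows that $P^k(x,\cdot)=\sigma+\sigma'$, where $0\le\sigma\le\ee\sqrt k\,\mu$, and $\sigma'\ge0$ has mass at most $\ee\sqrt{kL}\,\ee^{-\rho_0k/2}$. Another $k$ steps shrink the $L^2(\mu)$ norm of the centered density of $\sigma$ by a factor $(1-\gamma)^k\le\ee^{-\rho_0k/2}$. So $P^{2k}(x,\cdot)$ is within $\ee\sqrt k(\sqrt L+1)\ee^{-\rho_0k/2}$ of $\mu$, and the claim follows.
\end{proof}

\section{Application to the Jerrum-Sinclair Chain}\label{sec:app}

Let $X_e$ be the indicator that $e\in M$, and let $Y_v$ be the indicator that $v$ is free. Write $p_U$ for the probability under $\mu$ that all vertices of $U$ are free, with the shorthands $p_v$ and $p_{uv}$. Some lemmas allow nonuniform weights, meaning $\mu(M)\propto\prod_{e\in M}w_e$; otherwise $w_e=\lambda$. For $e=uv$ we have $\mu_e=w_ep_{uv}$. For $h\in\mathbb R^E$ and $b\in\mathbb R^V$, put $\|h\|^2=\sum_e\mu_eh_e^2$ and $\|b\|^2=\sum_vp_vb_v^2$.

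Links are induced subgraphs, so in Theorem~\ref{thm:EI} it suffices to prove~\eqref{eq:EI} for $G$ itself with $s=\lambda$.

\subsection{Switching alternating paths}\label{sec:switch}

Let $M,M'\sim\mu$ be independent, with arbitrary weights. The components $C$ of $M\sd M'$ are alternating paths and cycles. Given the multiset $M\uplus M'$, the two alternating halves of each component are assigned to $M$ and $M'$ by independent fair coins. In particular $g(M)$ and $g(M')$ have the same conditional law for every $g$. The Efron-Stein inequality then gives, as in~\cite{LM26},
\begin{equation}\label{eq:cube}
\Var_\mu g\le2\,\E\Var\bigl[g(M)\mid M\uplus M'\bigr]\le\frac12\,\E\sum_C\bigl(g(M)-g(M\sd C)\bigr)^2.
\end{equation}
Switching $C$ changes the free set only at the two ends of a path. A vertex $v$ is such an end with probability at most $2p_v$. Hence
\begin{equation}\label{eq:monomer}
\Var_\mu\Bigl(\sum_vb_vY_v\Bigr)\le2\|b\|^2.
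\end{equation}

\begin{lemma}\label{lem:switch}
For uniform weight $\lambda$, distinct $u,v\in V$, and $U\subseteq V$,
\[
p_up_v\le(1+\lambda)p_{uv}\qquad\text{and}\qquad-|U|\le\frac{d\log p_U}{d\log\lambda}\le0.
\]
\end{lemma}

\begin{proof}
For any graph $G'$ containing $u$, take independent monomer-dimer samples $M$ on $G'-u$ and $M'$ on $G'$. Let $C$ be the path of $M\sd M'$ starting at $u$, possibly empty. Switching $C$ in both matchings is a weight-preserving bijection, so $M\sd C$ is a sample on $G'$. It has $|M|$ or $|M|+1$ edges. Its free set differs in exactly one vertex from the free set of $M$ in $G'-u$.

The derivative in the statement equals $\E_{G-U}|M|-\E_G|M|$, so the second claim follows by deleting one vertex at a time. For the first claim, let $k(M)$ count the free neighbors of $v$. Then $1/p_v=1+\lambda\E_{G-v}k$ and $p_u/p_{uv}=1+\lambda\E_{G-v-u}k$. The coupling on $G'=G-v$ gives $p_u/p_{uv}\le1/p_v+\lambda\le(1+\lambda)/p_v$.
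\end{proof}

\subsection{Covariance bounds}

The case $b=0$ of the next lemma is due to~\cite{CCCYZ25}. A joint bound with coefficient $1+O(\sqrt\lambda)$ appears in~\cite{MY26}. We need the coefficient of $\|b\|^2$ to be exactly $1$, and we get this from the Bochner identity of~\cite{BCDP06,GJMPPS26}.

\begin{lemma}\label{lem:small}
If $w_e\le\eta<1$ for all $e$, then
$\Var_\mu\bigl(\sum_eh_eX_e+\sum_vb_vY_v\bigr)\le\frac{\|h\|^2}{1-\eta}+\|b\|^2$.
\end{lemma}

\begin{proof}
Let $A=A(M)$ be the set of edges with both ends free, and put $D_eg(M)=g(M+e)-g(M)$ for $e\in A$. The generator
\[
\mathcal Lg(M)=\sum_{e\in M}\bigl(g(M-e)-g(M)\bigr)+\sum_{e\in A}w_eD_eg(M)
\]
is reversible, with Dirichlet form $\cD_\mu(g,g')=\E\sum_{e\in A}w_eD_eg\,D_eg'$. For $e=uv\in A$, let $\mathcal L_e$ be the same generator on $G-u-v$. Comparing $\mathcal Lg(M+e)$ with $\mathcal Lg(M)$ term by term gives
\[
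D_e\mathcal Lg=-D_eg+\mathcal L_eD_eg-\sum_{e'\in A:\,e'\cap e\ne\emptyset}w_{e'}D_{e'}g.
\]
Insert this into $\E(\mathcal Lg)^2=-\cD_\mu(g,\mathcal Lg)$. The term with $\mathcal L_e$ contributes a Dirichlet form on $G-u-v$, which is nonnegative. Put $d_v=\sum_{e\in A,\,e\ni v}w_eD_eg$. Since $G$ is simple, the last term contributes $\E\bigl[\sum_vd_v^2-\sum_{e\in A}w_e^2(D_eg)^2\bigr]$. Therefore
\[
\E(\mathcal Lg)^2\ge(1-\eta)\,\cD_\mu(g,g)+\E\sum_vd_v^2.
\]
Let $F$ be the function in the statement, and solve $-\mathcal Lg=F-\E F$. We have $D_{uv}F=h_{uv}-b_u-b_v$ and $d_v=Y_vd_v$. By Cauchy-Schwarz,
\[
\Var F=\cD_\mu(F,g)=\E\sum_{e\in A}w_eh_eD_eg-\E\sum_vb_vY_vd_v
\le\Bigl(\frac{\|h\|^2}{1-\eta}+\|b\|^2\Bigr)^{1/2}\bigl(\E(\mathcal Lg)^2\bigr)^{1/2}.
\]
Finally, $\E(\mathcal Lg)^2=\Var F$.
\end{proof}

Up to its constant, the next lemma is the covariance bound of Chen, Chen and Zhang~\cite{CCZ26}. We include a short proof along the same lines.

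\begin{lemma}\label{lem:large}
If $w_e\le\eta$ for all $e$, then $\Var_\mu\bigl(\sum_eh_eX_e\bigr)\le(10+30\eta)\|h\|^2$.
\end{lemma}

\begin{proof}
Let $F_h=\sum_eh_eX_e$, $Q=\sum_{uv\in E}w_{uv}h_{uv}Y_uY_v$ and $Q_u=\sum_{v\sim u}w_{uv}h_{uv}Y_v$. For $e=uv$ and any $g$, we have $\E[X_eg(M)]=w_e\E[Y_uY_v\,g(M+e)]$. This gives $\Var F_h=\|h\|^2+\Cov(F_h,Q)$, and hence $\Var F_h\le2\|h\|^2+\Var Q$.

Switching a path with ends $u,v$ changes $Q$ by a signed sum of at most three terms. Two are $Q_u$ and $Q_v$, each evaluated in the state where that end is free. The third is $w_{uv}h_{uv}$, present only if $uv\in E$ and both ends are free in the same state. Since switching preserves the law of $(M,M')$, inequality~\eqref{eq:cube} gives
\[
\Var Q\le3\sum_u\E[Y_uQ_u^2]+3\eta\|h\|^2.
\]
Put $\partial_uh=\sum_{e\ni u}\mu_eh_e$. Applying~\eqref{eq:monomer} on $G-u$ gives $\E[Y_uQ_u^2]\le(\partial_uh)^2/p_u+2\eta\sum_{e\ni u}\mu_eh_e^2$. Altogether,
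\begin{equation}\label{eq:div}
\Var F_h\le(2+15\eta)\|h\|^2+3\sum_u(\partial_uh)^2/p_u.
\end{equation}
Now put $h'_{uv}=h_{uv}-b_u-b_v$, with $b$ chosen to minimize $\|h'\|^2+\|b\|^2$. The minimum is at most $\|h\|^2$, and at the minimizer $\partial_uh'=p_ub_u$. Since $F_h=F_{h'}+\sum_vb_v(1-Y_v)$, inequalities~\eqref{eq:monomer} and~\eqref{eq:div} give $\Var F_h\le(4+30\eta)\|h'\|^2+10\|b\|^2$.
\end{proof}

\subsection{Bounded external fields}

From now on the weight is uniform. For $0<\alpha\le1$, $a\in[0,\infty)^E$ and $y\in[1,\infty)^V$, define
\[
W(a,y)=\E_{M\sim\mu}\prod_{e\in M}(a_e/\mu_e)^\alpha\prod_{v\text{ free}}y_v.
\]
As in~\cite{AJKPV22}, covariance bounds under external fields give concavity, and concavity gives a tangent bound.

\begin{lemma}\label{lem:tangent}
Let $K\ge1$, and suppose $a_e\le K\mu_e$ for all $e$. Then
\[
\log W(a,y)\le\alpha\sum_e(a_e-\mu_e)+\sum_vp_v(y_v-1)
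\]
in each of the following cases:
\begin{enumerate}
\item[(i)] $\alpha\le1-K\lambda$;
\item[(ii)] $\alpha=1/(100+100\lambda)$, $K=\ee^{1/\alpha}$, and $y=\one$.
\end{enumerate}
\end{lemma}

\begin{proof}
By continuity assume $a>0$. Interpolate linearly from $((\mu_e)_e,\one)$ at $t=0$ to $(a,y)$ at $t=1$, and let $\phi(t)$ be the value of $\log W$. The claim is $\phi(1)\le\phi(0)+\phi'(0)$, so it suffices to show that $\phi$ is concave.

At time $t$, the tilted distribution is a monomer-dimer distribution with edge weights
\[
w_{uv}=\frac{\lambda\,(a_{uv}(t)/\mu_{uv})^\alpha}{y_u(t)\,y_v(t)}\le\lambda K^\alpha .
\]
Put $h_e=a_e'(t)/a_e(t)$ and $b_v=y_v'(t)/y_v(t)$. With the variance and norms taken in the tilted distribution,
\[
\phi''(t)=\Var\Bigl(\alpha\sum_eh_eX_e+\sum_vb_vY_v\Bigr)-\alpha\|h\|^2-\|b\|^2.
\]
This is nonpositive by Lemma~\ref{lem:small} in case (i), and by Lemma~\ref{lem:large} with $\eta=\ee\lambda$ in case (ii).
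\end{proof}

\subsection{Entropic independence at all weights}

\begin{proof}[Proof of Theorem~\ref{thm:EI}, part 1]
We first show that every $T\subseteq E$ satisfies
\begin{equation}\label{eq:spread}
\mu(T\subseteq M)\le\prod_{e\in T}\Gamma\mu_e,\qquad\text{where }\Gamma=\ee^{2+5\lambda}.
\end{equation}
Let primes refer to the weight $\lambda'=\min\{\lambda,1/2\}$, and fix $U\subseteq V$. Apply Lemma~\ref{lem:tangent}(i) at weight $\lambda'$, with $K=1$, $a_e=\mu'_e$, $y_v=1/p'_v$ on $U$, and $y_v=1$ elsewhere. This gives $p'_U\le\prod_{v\in U}\ee p'_v$. By Lemma~\ref{lem:switch}, $p_U\le p'_U$ and $p'_v\le(1+2\lambda)p_v$. So if $T$ is a matching with vertex set $U$,
\[
\mu(T\subseteq M)=\lambda^{|T|}p_U\le\prod_{uv\in T}\ee^2(1+2\lambda)^2\lambda p_up_v.
\]
Since $\lambda p_up_v\le(1+\lambda)\mu_{uv}$, this proves~\eqref{eq:spread}.

Let $\alpha$ and $K$ be as in Lemma~\ref{lem:tangent}(ii), and let $B=\{e:\nu_e>K\mu_e\}$. Apply that lemma with $a_e=\nu_e$ outside $B$ and $a_e=\mu_e$ on $B$. By~\eqref{eq:DV},
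\[
\alpha\sum_{e\notin B}\psi(\nu_e,\mu_e)\le\KL(\nu\|\mu).
\]
For $e\in B$ put $z_e=\nu_e/(\Gamma\mu_e)$. Expanding the product and using~\eqref{eq:spread}, we get $\E_\mu\prod_{e\in B}(1+z_eX_e)\le\exp(\sum_{e\in B}\nu_e)$. Since $\log K\ge2(1+\log\Gamma)$, inequality~\eqref{eq:DV} gives
\[
\KL(\nu\|\mu)\ge\sum_{e\in B}\nu_e\Bigl(\log\frac{\nu_e}{\mu_e}-\log\Gamma-1\Bigr)\ge\frac12\sum_{e\in B}\psi(\nu_e,\mu_e).
\]
Adding the two estimates gives~\eqref{eq:EI} with $\kappa=1/\alpha+2$.
\end{proof}

\subsection{The maximum principle at small weights}

\begin{proof}[Proof of Theorem~\ref{thm:EI}, part 2]
Let $\lambda\le240^{-4}$, and set
\[
\tau=\sqrt\lambda,\qquad\delta=120\sqrt\tau\le\tfrac12,\qquad\alpha=1-\delta,\qquad\varphi(x)=x+120(x-\tau)_+^{3/2}.
\]
Note that $\ee^4\lambda\le\tau\le\delta$. We claim that, everywhere on $[0,\infty)^E\times[1,\infty)^V$,
\begin{equation}\label{eq:Phi}
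\Phi(a,y):=\log W(a,y)-\alpha\sum_e\bigl(\varphi(a_e)-\mu_e\bigr)-\sum_vp_v(y_v-1)\le0.
\end{equation}
This implies the theorem. Indeed, taking $a_e=\nu_e$ and $y=\one$ in~\eqref{eq:Phi} and using~\eqref{eq:DV},
\[
\KL(\nu\|\mu)\ge\alpha\sum_e\psi(\nu_e,\mu_e)-120\alpha\sum_e(\nu_e-\tau)_+^{3/2}.
\]
Moreover $1/\alpha\le1+2\delta$ and $(\nu_e-\tau)_+\le1$.

\paragraph{The maximizer.}
The function $\Phi$ is continuous and tends to $-\infty$ at infinity, so it has a maximizer $(a,y)$. Let $\pi$ be the distribution obtained by tilting $\mu$ by the product that defines $W(a,y)$. Write $\pi_e=\E_\pi X_e$ and $\pi_v=\E_\pi Y_v$. First-order optimality gives
\begin{equation}\label{eq:foc}
\pi_e=a_e\varphi'(a_e),\qquad\pi_v\le p_vy_v.
\end{equation}
If $a_e=0$, both sides of the first relation vanish.

Call an edge \emph{heavy} if $a_e>\ee^4\mu_e$. If no edge is heavy, then $\Phi(a,y)\le0$ by Lemma~\ref{lem:tangent}(i) with $K=\ee^4$, and~\eqref{eq:Phi} follows. So suppose there is a heavy edge; we derive a contradiction.

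Choose a heavy edge $e=uv$ with $a_e$ as large as possible, and let $\xi=\varphi'(a_e)\ge1$. An edge $g$ that is not heavy has $a_g\le\ee^4\lambda\le\tau$. Hence
\begin{equation}\label{eq:xi}
\varphi'(a_g)\le\xi\qquad\text{for every edge }g.
\end{equation}

\paragraph{Deleting the ends of $e$.}
Obtain $(\hat a,\hat y)$ from $(a,y)$ by setting $\hat a_g=0$ for every edge $g$ that meets $e$, including $e$ itself, and setting $\hat y_u=1/p_u$ and $\hat y_v=1/p_v$. Only matchings of $G-u-v$ contribute to $W(\hat a,\hat y)$. Adding $e$ puts these in bijection with the matchings that contain $e$. Therefore
\[
\frac{W(\hat a,\hat y)}{W(a,y)}=\frac{\pi_e}{\lambda p_up_v\,(a_e/\mu_e)^\alpha}\ge\frac{\xi\,(a_e/\mu_e)^{\delta}}{1+\lambda},
\]
where we used~\eqref{eq:foc} and $\lambda p_up_v\le(1+\lambda)\mu_e$. Since $e$ is heavy,
\begin{equation}\label{eq:gain}
\log\frac{W(\hat a,\hat y)}{W(a,y)}\ge\log\xi+4\delta-\lambda.
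\end{equation}
On the other hand, $\Phi(\hat a,\hat y)\le\Phi(a,y)$. For $x\in\{u,v\}$, \eqref{eq:foc} gives $1-p_xy_x\le1-\pi_x=\sum_{g\ni x}\pi_g$. Thus
\begin{align}
\log\frac{W(\hat a,\hat y)}{W(a,y)}
&\le\sum_{x\in e}(1-p_xy_x)-\alpha\sum_{g\cap e\ne\emptyset}\varphi(a_g)\notag\\
&\le\sum_{x\in e}\sum_{g\ni x}\bigl(\pi_g-\alpha\varphi(a_g)\bigr)+\alpha\varphi(a_e).\label{eq:loss}
\end{align}

\paragraph{The contradiction.}
For $x>\tau$, write $x=\tau+\sigma^2$ with $\sigma>0$. Then $\varphi'(x)=1+180\sigma$ and $x\varphi'(x)-\varphi(x)=60\sigma x+120\sigma\tau$. Since $2\sigma\sqrt\tau\le x$, we obtain
\[
0\le x\varphi'(x)-\varphi(x)\le x\Bigl(\frac{\varphi'(x)-1}3+\frac\delta2\Bigr).
\]
This also holds for $0\le x\le\tau$. Together with~\eqref{eq:foc} and~\eqref{eq:xi}, it shows that every edge $g$ satisfies $\varphi(a_g)\le\pi_g$ and
\[
\pi_g-\alpha\varphi(a_g)\le\pi_g\Bigl(\frac{1-1/\xi}3+\frac{3\delta}2\Bigr).
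\]
The marginals at a vertex sum to at most $1$, and $1-1/\xi\le\log\xi$. So~\eqref{eq:loss} is at most $\frac23\log\xi+3\delta+\pi_e$. Comparing with~\eqref{eq:gain},
\begin{equation}\label{eq:contra}
\tfrac13\log\xi+\delta-\lambda\le\pi_e.
\end{equation}
As $\pi_e\le1$ and $\delta>\lambda$, this forces $\xi<21$. Also $a_e\le\tau+(\xi-1)^2/180^2$, and $3\xi^2(\xi-1)\le180^2$ for $\xi\le21$. Therefore
\[
\pi_e=\xi a_e\le21\tau+\tfrac13(1-1/\xi)\le21\tau+\tfrac13\log\xi.
\]
Now~\eqref{eq:contra} gives $120\lambda^{1/4}\le\lambda+21\sqrt\lambda$, which is false. This proves~\eqref{eq:Phi}.
\end{proof}

\subsection{The base case of the log-Sobolev inequality}

\begin{proof}[Proof of Lemma~\ref{lem:base}]
Let $\E_\mu f=1$ and $\nu=f\mu$, and put $q_{uv}=\E_\nu[Y_uY_v]$. We first show that
\begin{equation}\label{eq:pairs}
\sum_{uv\in E}(q_{uv}-p_{uv})^2\le16\Delta\KL(\nu\|\mu).
\end{equation}
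Fix a matching $E_0\subseteq E$ and let $Q=\sum_{uv\in E_0}\theta_{uv}Y_uY_v$. In the setting of Section~\ref{sec:switch}, $Q(M)-Q(M')$ has mean zero given $M\uplus M'$. The coin of a component $C$ changes it by at most $2c_C$, where $c_C$ is the sum, over the ends of $C$, of $|\theta_e|$ for the edge $e\in E_0$ at that end, if any. We have $\sum_Cc_C^2\le4\sum_e\theta_e^2$. Jensen's inequality and the bounded differences inequality give
\[
\E_\mu\ee^{Q-\E_\mu Q}\le\E\,\ee^{Q(M)-Q(M')}\le\exp\Bigl(2\sum_e\theta_e^2\Bigr).
\]
Taking $\theta_{uv}=(q_{uv}-p_{uv})/4$ in~\eqref{eq:DV} yields $\sum_{uv\in E_0}(q_{uv}-p_{uv})^2\le8\KL(\nu\|\mu)$. Since $E$ splits into at most $2\Delta$ matchings, \eqref{eq:pairs} follows.

For $e=uv$ we have $p_{uv}\ge1-2\Delta\lambda\ge1/2$, so $\mu_e\ge\lambda/2$. The elementary bound $\psi(x,1)\le(3+\log_+x)(\sqrt x-1)^2$ then gives
\[
\psi(\nu_e,\mu_e)\le2\log\tfrac1\lambda\cdot(\sqrt{\nu_e}-\sqrt{\mu_e})^2
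\le2\log\tfrac1\lambda\cdot\Bigl(2\bigl(\sqrt{\nu_e}-\sqrt{\lambda q_{uv}}\bigr)^2+4\lambda(q_{uv}-p_{uv})^2\Bigr).
\]
Here $\nu_e=\E_\mu[X_ef(M)]$ and $\lambda q_{uv}=\E_\mu[X_ef(M-e)]$. By the triangle inequality in $L^2(\mu)$, $\sum_e(\sqrt{\nu_e}-\sqrt{\lambda q_{uv}})^2\le\cD_\mu(\sqrt f,\sqrt f)$. Hence
\[
\sum_e\psi(\nu_e,\mu_e)\le\log\tfrac1\lambda\cdot\bigl(4\cD_\mu(\sqrt f,\sqrt f)+128\lambda\Delta\KL(\nu\|\mu)\bigr).
\]
The same bound holds on every link and at every smaller weight. Insert it into Lemma~\ref{lem:local}(a), use Lemma~\ref{lem:local}(b) and $H(t)\le H(0)$, and integrate over $t\ge0$. Since $H(\infty)=0$,
\[
H(0)\le\bigl(1+\log\tfrac1\lambda\bigr)\bigl(4\cD_\mu(\sqrt f,\sqrt f)+128\lambda\Delta H(0)\bigr).
\]
Finally, $128\lambda\Delta(1+\log\frac1\lambda)\le256\Delta\sqrt\lambda<1/5$.
\end{proof}

\subsection{Lower bounds}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
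When either chain selects an isolated edge, it resamples that edge from its stationary law with a fixed probability in $[1/2,1]$. So the centered indicator of this edge is an eigenfunction, and $\rho_0\le2\gamma\le2/m$.

Now start with all $r$ isolated edges occupied, and run $\lfloor\frac14m\log r\rfloor$ steps. Each of them remains unselected with probability at least $r^{-0.35}$. The expected number of occupied isolated edges therefore exceeds its stationary value by at least $r^{0.65}/(1+\lambda)$. This number has variance $O(r)$ under both laws, because the events of not having been resampled are negatively correlated. Chebyshev's inequality shows that the total variation distance tends to $1$.

For the last claim, let $f$ indicate that $M$ contains a fixed perfect matching of the component $K_{2k}$, and let $\theta=\E_\mu f\le1/(2k-1)!!$. Only $k$ down moves leave this event. Hence $\cE_P(f,f)\le\theta k/m$, while $\Ent_\mu f=\theta\log(1/\theta)=\Omega(\theta k\log k)$.
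\end{proof}

\section{Polynomial Dependence on the Edge Weight}\label{sec:poly}

Theorem~\ref{thm:main} deteriorates exponentially in $\lambda$. The bound $\gamma(\PJ)=\Omega(1/(\lb^3\log^2(1+\lb)\Delta m))$ of~\cite{CFJMYZ25} is polynomial in $\lambda$ but loses a factor $\Delta$. We show that $\log n$ can replace this factor.

\begin{theorem}\label{thm:poly}
For every simple graph and every $\lambda>0$, $\ \gamma(\PJ)=\Omega\bigl(1/(\lb^2m\log n)\bigr)$.
\end{theorem}

We apply the unwinding and encoding of~\cite{JS89} to one component in~\eqref{eq:cube} at a time. The new point is to weight each step by the probability that the component would have ended there.

\begin{proof}
Let $\E_\mu f=0$ and write $\nabla_C=f(M)-f(M\sd C)$. By~\eqref{eq:cube} and the symmetry of switching,
\[
\Var_\mu f\le\E\sum_C\nabla_C^2\,\one\bigl[|f(M)|\ge|f(M\sd C)|\bigr].
\]
Orient each component by a fixed rule. List its $M'$-edges in order as $u_1v_1,\dots,u_kv_k$, so that $v_iu_{i+1}\in M$ for $i<k$. If $C$ is a path that begins with an $M$-edge, call this edge $v_0u_1$. Let $\cA_i$ be the set of matchings that contain $u_1v_1,\dots,u_{i-1}v_{i-1}$ and, if $v_0$ is defined, leave $v_0$ free. Put $\omega_i=\mu(u_i\text{ is free}\mid\cA_i)>0$. Call $C$ \emph{long} if $\sum_{i\le k}\omega_i>\ell:=\log(16n)$, and \emph{short} otherwise.

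\paragraph{Long components.}
Fix $M$, the vertex $u_1$, and whether $v_0$ is defined. Reveal $M'$ along the alternating walk from $u_1$, first checking that $v_0$ is free if it is defined. Given the past, $u_i$ is free in $M'$ with probability $\omega_i$. So $\ee^{\omega_1+\dots+\omega_i}\one[u_1,\dots,u_i\text{ are covered by }M']$ is a supermartingale, and a long component appears with probability at most $\ee^{-\ell}$.

Given $M$, the expected number of long components is thus at most $2n\ee^{-\ell}=1/8$. Each contributes at most $4f(M)^2$. Hence $\Var_\mu f\le2\,\E\sum_{C\text{ short}}\nabla_C^2$.

\paragraph{Short components.}
To pass from $M$ to $M\sd C$, first delete the $M$-edge at $v_k$ if there is one. (If $k=0$, delete the only edge of $C$.) Then insert $u_iv_i$ for $i=k,\dots,1$, each by an exchange or an up move. Let $\nabla_0$ and $\nabla_i$ be the corresponding changes in $f$. By Cauchy-Schwarz,
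\[
\nabla_C^2\le(1+\ell)\Bigl(\nabla_0^2+\sum_{i=1}^k\nabla_i^2/\omega_i\Bigr).
\]
We bound the total coefficient of each transition in the expectation of the last factor. A down move out of $M$ has coefficient at most $\mu(M)$, since $M'$ and the deleted edge determine $C$.

Next fix a move out of a state $N$ that inserts the oriented edge $uv$, and suppose it is step $i$ for $(M,M',C)$. Let $N^*=(M\uplus M')-N-uv$, with the edge $v_ku_1$ also removed if $C$ is a cycle. Then $N^*$ is a matching in $\cA_i$ that leaves $u$ free. Moreover $\mu(M)\mu(M')=\lambda^j\mu(N)\mu(N^*)$, where $j=1$ for a path and $j=2$ for a cycle.

Given $j$, the matching $N^*$ determines $(M,M',C)$. Indeed, $C$ consists of $uv$, the components of $u$ and $v$ in $N\sd N^*$, and, when $j=2$, the edge joining their other ends. Outside $C$ we have $M=N$ and $M'=N^*$.

The event $\cA_i$ specifies the maximal alternating walk that leaves $u$ by its $N$-edge. So for fixed $N$ and $u$, the distinct events $\cA$ that can occur as $\cA_i$ are disjoint. For each $j$, therefore,
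\[
\sum_{N^*}\frac{\mu(N^*)}{\omega_i}\le\sum_{\cA}\frac{\mu(\cA,\ u\text{ is free})}{\mu(u\text{ is free}\mid\cA)}=\sum_{\cA}\mu(\cA)\le1.
\]
Counting both orientations of the edge, the move has coefficient at most $2(\lambda+\lambda^2)\mu(N)$.

Down moves have probability $1/(\lb m)$, and the other moves have probability at least $\min\{1,\lambda\}/m$. So every transition $N\to N'$ has coefficient at most $4\lb^2m\,\mu(N)\PJ(N,N')$. We conclude that $\Var_\mu f\le16(1+\ell)\lb^2m\,\cE_{\PJ}(f,f)$.
\end{proof}

\section{Related Work and Future Directions}

The scheme of integrating a local inequality along the field dynamics and passing to a limit is taken from~\cite{CFYZ21,CE22,CCCYZ25}. Earlier entropy versions assume an inequality without overflow. The criterion of~\cite{MY26} needs only covariance bounds and marginal bounds, and loses a logarithmic factor. The new ingredients here are the overflow term and the maximum principle that proves Theorem~\ref{thm:EI}. The vertex-deletion step in that proof is in the spirit of Schrijver's inductive proof of Br\`egman's theorem~\cite{Sch78}.

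For fixed $\lambda$, Theorem~\ref{thm:simple} answers the question of~\cite{CFJMYZ25} about the sharp worst-case mixing time. The dependence on $\lambda$ remains open. A single $4$-cycle component forces relaxation time $\Omega(\lambda m)$ for large $\lambda$, and Theorem~\ref{thm:poly} gives $O(\lb^2m\log n)$. We do not know whether $\Tmix(\PZ)=O(\lb m\log n)$, or even $\lb^{O(1)}m\log n$, holds on all graphs.

Theorem~\ref{thm:general} applies to any downward-closed family. It would be interesting to verify its hypothesis for $b$-matchings, where degree-free covariance bounds are already available~\cite{CCZ26}.

\end{document}
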